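\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}

\title{Non-isomorphic hyperfinite subfactors with principal graph $A_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every integer $n\geq 5$ we construct a continuum of pairwise non-isomorphic subfactors of the hyperfinite II$_1$ factor $R$, all of index $n$ and with principal graph $A_\infty$. We show that such subfactors cannot be classified by countable structures, even after tensoring with $R$. Our examples are limits of finite dimensional commuting squares, and the main step is to prove that they remember these squares asymptotically. They also have trivial relative fundamental group.
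\end{abstract}

\section{Introduction}

Let $R$ be the hyperfinite II$_1$ factor. A \emph{hyperfinite subfactor} is an inclusion $P\subset Q$ of finite index (\cite{Jo1}) in which both algebras are isomorphic to $R$. Two subfactors are \emph{isomorphic} if an isomorphism of the larger algebras carries one smaller algebra onto the other. The \emph{standard invariant} of $P\subset Q$ is the system of relative commutants in its Jones tower
$$P=Q^{(0)}\subset Q=Q^{(1)}\subset Q^{(2)}\subset\cdots .$$
The algebra $P'\cap Q^{(k)}$ always contains the Temperley--Lieb algebra generated by the Jones projections $e_1,\dots,e_{k-1}$. For index at least 4, the subfactor has \emph{principal graph $A_\infty$} when these two algebras are equal for all $k$. The standard invariant then carries no information besides the index.

Hyperfinite subfactors are usually built from finite dimensional commuting squares (see \cite{JS}). We will use the following ones (\cite{Ba2}). A \emph{magic unitary} over a unital $*$-algebra $A$ is a matrix $u\in M_n(A)$ whose rows and columns are partitions of unity into projections. If $A$ is a matrix algebra, then
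$$\begin{matrix}
\C^n & \subset & A\otimes\C^n\\
\cup & & \cup\\
\C & \subset & A
\end{matrix}$$
is a commuting square, the upper inclusion being $\delta_i\mapsto\sum_j u_{ij}\otimes\delta_j$. A pair of orthogonal maximal abelian $*$-subalgebras of $M_n(\C)$, or equivalently a complex Hadamard matrix, gives a magic unitary made of rank one projections (\cite{BaN}). Repeating the corresponding square produces a \emph{spin model subfactor} of index $n$.

Beauchamp and Nicoara (\cite{BeN}) found a one-parameter family $H(\theta)$ of self-adjoint Hadamard matrices of order 6. They conjectured that its subfactors have principal graph $A_\infty$, and they pointed out the difficulty of telling apart subfactors that come from a family of commuting squares. Bisch and Nicoara (\cite{BiN}) have recently shown that the principal graph is $A_\infty$ for all real Hadamard matrices of order $n>4$ with $n\equiv 4\pmod 8$. This leads to a basic question: is a hyperfinite subfactor with principal graph $A_\infty$ determined by its index?

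At index 4 the answer is yes, by Popa's classification of amenable subfactors (\cite{Po}). Without amenability the standard invariant need not be complete. Bisch, Nicoara and Popa (\cite{BNP}) obtained continuous families of irreducible hyperfinite subfactors of index 6 with the same standard invariant, and Brothier and Vaes (\cite{BV}) obtained unclassifiably many. These examples have the form $R^H\subset R\rtimes K$. They are distinguished through the action of the non-amenable group generated by the finite groups $H$ and $K$, in the line of Jones' converse to Ocneanu's theorem (\cite{Jo2}). A subfactor with principal graph $A_\infty$ has no intermediate subfactor, and its standard invariant provides no such group. As far as we know, not even two non-isomorphic hyperfinite subfactors with principal graph $A_\infty$ and the same index had been found.

We answer the question negatively at every integer index $n\geq5$. We construct hyperfinite subfactors $P_s\subset Q_s$ of index $n$ and principal graph $A_\infty$, indexed by the sequences $s\in[0,1]^{\mathbb N}$, such that
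$$\sum_j|s_j-\tilde s_j|<\infty\ \Longrightarrow\ (P_s\subset Q_s)\cong(P_{\tilde s}\subset Q_{\tilde s})\ \Longrightarrow\ s_j-\tilde s_j\to0 .$$
The second implication remains true after tensoring with $R$. It follows that there is a continuum of isomorphism classes, and that countable structures cannot serve as complete invariants. The case $n=5$ also shows that the standard invariant of an irreducible hyperfinite subfactor fails to be complete below the index 6 of \cite{BNP}, \cite{BV}.

The idea is to use a different commuting square at each step. Our squares come from representations of $PSL_2(\mathbb F_p)$, for a rapidly growing sequence of primes. Selberg's theorem gives each new square a spectral gap against everything of much smaller dimension. The compactness argument for this is modelled on that of Junge and Pisier (\cite{JP}). The gap forces an isomorphism of subfactors to match the two sequences of squares asymptotically. To compute the principal graph we use known generation theorems for quantum permutation groups (\cite{Ba3}, \cite{BCF}). The existence of a single $A_\infty$ subfactor of index $n$ follows from those theorems, and we do not claim it as new.

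In the final section we show that the amplifications of each $P_s\subset Q_s$ are pairwise non-isomorphic, and we compare our examples with spin models. We do not treat non-integer indices, and we do not decide whether the spin model subfactors of the matrices $H(\theta)$ are isomorphic to one another.

\section{Hyperfinite subfactors with principal graph $A_\infty$}

This section is devoted to the following theorem. Tensor products of factors are von Neumann tensor products.

\begin{thm}\label{main}
Let $n\geq5$ be an integer. There are hyperfinite subfactors $P_s\subset Q_s$, indexed by $s=(s_j)_{j\geq1}\in[0,1]^{\mathbb N}$, with the following properties.

\noindent\textbf{(a).} Each $P_s\subset Q_s$ has index $n$ and principal graph $A_\infty$.

\noindent\textbf{(b).} If $\sum_j|s_j-\tilde s_j|<\infty$, then $P_s\subset Q_s$ and $P_{\tilde s}\subset Q_{\tilde s}$ are isomorphic.

\noindent\textbf{(c).} If $P_s\otimes R\subset Q_s\otimes R$ and $P_{\tilde s}\otimes R\subset Q_{\tilde s}\otimes R$ are isomorphic, then $s_j-\tilde s_j\to0$.
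\end{thm}

\begin{obs}
The constant sequences give a one-parameter family of pairwise non-isomorphic subfactors. Moreover, no Borel map from $[0,1]^{\mathbb N}$ to the countable structures of a countable language is a complete isomorphism invariant for the subfactors $P_s\subset Q_s$, or for their tensor products with $R$.

To see this, write $s_j=\frac12+\frac1\pi\arctan x_j$ with $x\in\mathbb R^{\mathbb N}$. By (b), such an invariant is constant, up to isomorphism, on the cosets of $\ell^1$ in $\mathbb R^{\mathbb N}$. The translation action of $\ell^1$ on $\mathbb R^{\mathbb N}$ is turbulent, so by Hjorth's theorem (\cite[Chapter 3]{Hj}) the invariant is constant, up to isomorphism, on a comeager set. But by (c) every isomorphism class of subfactors is meager in $\mathbb R^{\mathbb N}$.
\end{obs}

\noindent We fix $n\geq5$. Normalized traces are denoted by $\tau$, and $E_B$ is the trace preserving conditional expectation onto $B$. A matrix algebra $A=M_d(\C)$ is regarded as a Hilbert space with norm $\|x\|_2=\tau(x^*x)^{1/2}$, and $A^0=A\ominus\C$. The products of clock and shift matrices form an orthonormal basis of $A$ consisting of unitaries. A bar denotes the conjugate of a Hilbert space or of an operator, and $\|\cdot\|_{\HS}$ is the unnormalized Hilbert--Schmidt norm.

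Let $\Gamma=PSL_2(\mathbb Z)=\langle a,b\mid a^2=b^3=1\rangle$, and put
$$(g_1,\dots,g_n)=(1,a,1,b,b^2,1,\dots,1).$$
Let $\varphi_1,\dots,\varphi_n$ be the columns of $F_2\oplus F_3\oplus 1_{n-5}$, where $F_2,F_3$ are the unitary Fourier matrices, and define
\begin{equation}\label{v}
v=\sum_{r=1}^n\varphi_r\varphi_r^*\otimes g_r\in M_n(\C\Gamma).
\end{equation}
The first two diagonal blocks of $v$ are circulant, and their entries are the spectral projections of $a$ and of $b$. Hence $v$ is a magic unitary. For $\sigma\in S_n$, let $v^\sigma$ be its conjugate by the permutation matrix of $\sigma$. It has the form (\ref{v}) for another orthonormal basis $\varphi_r$.

For a prime $p\geq5$, let $\rho_p:\Gamma\to M_p(\C)$ be the representation on the functions of sum zero on the projective line over $\mathbb F_p$. It is irreducible, because the action is doubly transitive. Thus the restriction $\pi_p$ of $\Ad\rho_p$ to $M_p(\C)^0$ has no non-zero invariant vector. A non-trivial element of $PSL_2(\mathbb F_p)$ fixes at most two points, so
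\begin{equation}\label{char}
\lim_{p\to\infty}\tau(\rho_p(g))=0\quad\text{for every }g\in\Gamma\setminus\{1\}.
\end{equation}

\noindent We begin with two norm estimates.

\begin{lem}\label{expander}
There is $\lambda_0<1$ with the following property. For every $D$, all sufficiently large primes $p$ satisfy
$$\Big\|\frac1n\sum_{r=1}^n c_r\otimes\pi_p(g_r)\Big\|\leq\lambda_0$$
for all contractions $c_1,\dots,c_n$ on a Hilbert space of dimension at most $D$.
\end{lem}

\begin{proof}
Selberg's theorem (\cite{Se}, see \cite[Chapter 4]{Lu}) gives $0<\varepsilon<1$ such that
$$\max(\|\pi(a)\xi-\xi\|,\|\pi(b)\xi-\xi\|)\geq\varepsilon\|\xi\|$$
whenever $\pi$ is a unitary representation of $\Gamma$ that factors through a congruence quotient and has no non-zero invariant vector. The operator $\frac1n\sum_r\pi(g_r)$ is a convex combination of projections. Its quadratic form is $\|\xi\|^2-\frac1{2n}\sum_r\|\pi(g_r)\xi-\xi\|^2$, so its norm is at most $\kappa=1-\varepsilon^2/(2n)$. This applies to $\pi_p\otimes\bar\pi_{p'}$ when $p\neq p'$, since $\Gamma$ maps onto $PSL_2(\mathbb F_p)\times PSL_2(\mathbb F_{p'})$.

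Choose $\sqrt\kappa<\lambda_0<1$. Suppose that the inequality fails for some $D$ and infinitely many $p$, with contractions $c_r^p$ on $\C^D$. Any two vectors of $\C^D\otimes M_p(\C)^0$ lie in $\C^D\otimes W$ for a subspace $W$ of dimension at most $2D$. Hence the operators $\pi_p(g_r)$ have simultaneous compressions $d^p_r\in M_{2D}(\C)$ such that
$$\Big\|\frac1n\sum_r c^p_r\otimes d^p_r\Big\|>\lambda_0,\qquad
\Big\|\frac1n\sum_r d^p_r\otimes\overline{d^{p'}_r}\Big\|\leq\kappa\quad(p\neq p').$$
Pass to a subsequence along which $c^p_r\to c_r$ and $d^p_r\to d_r$. Haagerup's Cauchy--Schwarz inequality (\cite{Ha}) now yields
$$\lambda_0\leq\Big\|\frac1n\sum_r c_r\otimes d_r\Big\|\leq\Big\|\frac1n\sum_r c_r\otimes\bar c_r\Big\|^{1/2}\Big\|\frac1n\sum_r d_r\otimes\bar d_r\Big\|^{1/2}\leq\sqrt\kappa,$$
a contradiction.
\end{proof}

\noindent Call an $n\times n$ matrix $V$ of operators \emph{bistochastic} if its entries are positive and each row and each column has sum 1. Such a matrix is a contraction, because
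$$\Big|\sum_{i,j}\langle V_{ij}\xi_j,\eta_i\rangle\Big|^2\leq\sum_{i,j}\langle V_{ij}\xi_j,\xi_j\rangle\sum_{i,j}\langle V_{ij}\eta_i,\eta_i\rangle=\|\xi\|^2\|\eta\|^2 .$$
The same is true of $V^t=(V_{ji})$. If $B$ is a matrix algebra and $V\in M_n(B)$ is bistochastic, define operators on the Hilbert space $B$ by
$$K^V_{ij}(x)=\sum_k V_{ik}\,x\,V_{jk}=\big(V(1_n\otimes x)V^*\big)_{ij}.$$
Left and right multiplications commute, so the matrix $K^V=(K^V_{ij})$ is again bistochastic. In particular $\|K^V\|\leq1$.

\begin{lem}\label{coeff}
Let $A,B$ be matrix algebras and let $V\in M_n(B)$ be bistochastic. Let $u=\rho(v^\sigma)$, where $\rho$ is a unitary representation of $\Gamma$ in $A$, so that $Vu\in M_n(B\otimes A)$ is bistochastic. If $X=(X_{ij})$ is a matrix of operators on a Hilbert space $\mathcal H$ and $\|X\|\leq1$, then there are contractions $c_r$ on $\mathcal H\otimes B$ such that
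$$\sum_{i,j}X_{ij}\otimes K^{Vu}_{ij}=\sum_{r=1}^n c_r\otimes\Ad\rho(g_r).$$
\end{lem}

\begin{proof}
Write $v^\sigma$ as in (\ref{v}) and put $\xi_{ir}=\sum_kV_{ik}\varphi_r(k)$. For $y\in B$ and $z\in A$ we have
$$K^{Vu}_{ij}(y\otimes z)=\sum_r\xi_{ir}\,y\,\xi_{jr}^*\otimes\rho(g_r)z\rho(g_r)^*.$$
The formula therefore holds with $c_r=\sum_{i,j}X_{ij}\otimes L_iR_j$, where $L_i(y)=\xi_{ir}y$ and $R_j(y)=y\xi_{jr}^*$. This operator is the product of the row $(1\otimes L_i)_i$, the matrix $X\otimes 1$ and the column $(1\otimes R_j)_j$. The row is a contraction, since $\|V^t\|\leq1$ gives $\sum_i\xi_{ir}\xi_{ir}^*\leq1$. The column is a contraction, since $\|V\|\leq 1$ gives $\sum_j\xi_{jr}^*\xi_{jr}\leq1$.
\end{proof}

\noindent We can now construct the subfactors. The parameters enter through a deformation of $\rho_p$. Let $h=ba+(ba)^{-1}\in\C\Gamma$, and define a representation $\rho_{p,\theta}$ of $\Gamma$ by
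$$\rho_{p,\theta}(a)=\rho_p(a),\qquad\rho_{p,\theta}(b)=e^{i\theta\rho_p(h)}\rho_p(b)e^{-i\theta\rho_p(h)}.$$
As $\|\rho_p(h)\|\leq2$, we have
\begin{equation}\label{lip}
\|\rho_{p,\theta}(g_r)-\rho_{p,\theta'}(g_r)\|\leq4|\theta-\theta'|.
\end{equation}
Expanding the exponentials and using (\ref{char}), we see that
\begin{equation}\label{f}
\lim_{p\to\infty}\tau(\rho_{p,\theta}(ab))=f(\theta):=\tau(ae^{i\theta h}be^{-i\theta h})
\end{equation}
uniformly on bounded intervals, where the last trace is taken in the group von Neumann algebra of $\Gamma$. The function $f$ is analytic, with $f(0)=0$ and $f'(0)=i\tau(hba-hab)=i$. We fix $\theta_*>0$ so small that $|f|$ is strictly increasing on $[0,\theta_*]$ and
$$\lambda:=\lambda_0+8\theta_*<1.$$

Choose primes $p_1<p_2<\cdots$ inductively, and put
$$A_m=M_{p_m}(\C),\qquad P_0=\C,\qquad P_m=A_1\otimes\cdots\otimes A_m .$$
We require that $p_m$ satisfy Lemma \ref{expander} for $D=4^m(\dim P_{m-1})^2$. Let $\ell=n!+1$, and let $(\sigma_m)$ be a sequence of permutations of period $\ell$ such that $\sigma_1,\dots,\sigma_{\ell-1}$ lists $S_n$. None of these choices depends on $s$. Given $s\in[0,1]^{\mathbb N}$, put $\theta_{j\ell}=\theta_*s_j$, put $\theta_m=0$ when $\ell$ does not divide $m$, and let
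$$u^m=\rho_{p_m,\theta_m}(v^{\sigma_m})\in M_n(A_m).$$
Here and in $q^m_i$ below, $m$ is an upper index.

Let $Q_m=P_m\otimes\C^n$, with minimal central projections $q^m_1,\dots,q^m_n$ of trace $1/n$. Extend $P_{m-1}\subset P_m$ to an embedding $Q_{m-1}\subset Q_m$ by
\begin{equation}\label{embed}
q^{m-1}_i=\sum_ju^m_{ij}\,q^m_j .
\end{equation}
This is a unital $*$-homomorphism because the columns of $u^m$ are partitions of unity. The condition on the rows gives $E_{P_m}(q_i^{m-1})=1/n$, so the embedding preserves the trace and forms a commuting square with $P_{m-1}\subset P_m$. We define $P_s\subset Q_s$ to be the weak closures of $\bigcup P_m\subset\bigcup Q_m$ in the trace representation. From now on we denote this inclusion by $P\subset Q$, and objects belonging to a second sequence $\tilde s$ carry a tilde.

Clearly $P\cong R$ and $E_P(q^m_i)=1/n$. From (\ref{embed}) we also get $q^m_j=\sum_iq^{m-1}_iu^m_{ij}$. It follows that, for each $m$, the elements $\sqrt n\,q^m_i$ form an orthonormal basis of the right $P$-module $L^2(Q)$. The operators $K^V$ appear in the following way. If $V\in M_n(P_m)$ is bistochastic and $r_i=\sum_kV_{ik}q^m_k$, then
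\begin{equation}\label{EK}
nE_P(r_i\,x\,r_j)=K^V_{ij}(x)\quad\text{for }x\in P_m .
\end{equation}

\begin{lem}\label{gap}
Let $V\in M_n(P_{m-1})$ be bistochastic. Let $X$ be a matrix of operators on a Hilbert space $\mathcal H$, with $\|X\|\leq1$ and $\dim\mathcal H\leq4^m\dim P_{m-1}$. Then $\frac1n\sum_{i,j}X_{ij}\otimes K^{Vu^m}_{ij}$ preserves $\mathcal H\otimes(P_m\ominus P_{m-1})$ and has norm at most $\lambda$ on this space.
\end{lem}

\begin{proof}
We have $P_m\ominus P_{m-1}=P_{m-1}\otimes A_m^0$, so invariance follows from Lemma \ref{coeff}. In the formula of that lemma, keep the $c_r$ and replace $\rho_{p_m,\theta_m}$ by $\rho_{p_m}$. By (\ref{lip}) this changes our operator by at most $8\theta_*$. Lemma \ref{expander} then applies.
\end{proof}

\noindent The next two lemmas are parts (a) and (b) of the theorem. The first needs some facts about Wang's quantum permutation group $S_n^+$, whose algebra is generated by a universal $n\times n$ magic unitary (\cite{Wa}).

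For a magic unitary $w$ and $\bi,\bj\in\{1,\dots,n\}^k$, write $w_{\bi\bj}=w_{i_1j_1}\cdots w_{i_kj_k}$. A vector $y\in(\C^n)^{\otimes k}$ is \emph{fixed} by $w$ if $\sum_{\bi}y(\bi)w_{\bi\bj}=y(\bj)1$ for all $\bj$. Let $\mathcal F_k$ be the space of vectors fixed by all magic unitaries, that is, by $S_n^+$. We use three published results.
\begin{itemize}
\item[(i)] For $n\geq4$, the dimension of $\mathcal F_k$ is the Catalan number $C_k$ (\cite{Ba1}).
\item[(ii)] No closed quantum subgroup lies strictly between $S_5$ and $S_5^+$ (\cite{Ba3}).
\item[(iii)] For $d\geq6$, $S_d^+$ is topologically generated by $S_d$ and $S_{d-1}^+$ (\cite{BCF}).
\end{itemize}
In a finite dimensional representation, a vector fixed by two quantum subgroups is fixed by the quantum subgroup that they topologically generate.

\begin{lem}\label{graph}
$Q$ is a factor, $[Q:P]=n$, and the principal graph of $P\subset Q$ is $A_\infty$.
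\end{lem}

\begin{proof}
We first show that a vector $y$ fixed by every $v^\sigma$ lies in $\mathcal F_k$. The character $a\mapsto-1$, $b\mapsto1$ sends $v$ to a transposition. So $y$ is fixed by all transpositions, and hence by $S_n$. The upper $5\times5$ block of $v$ realizes the dual of $\Gamma$ as a quantum subgroup of $S_5^+$. It is not contained in $S_5$, since $\C\Gamma$ is not commutative. By (ii), $y$ is fixed by $S_5^+\subset S_n^+$. By (iii) and induction, it is fixed by $S_n^+$.

Now we count the $P$-central vectors in the $k$-fold relative tensor product $\mathcal L=L^2(Q)\otimes_P\cdots\otimes_PL^2(Q)$. For each $m$, the vectors
$$q^m_{\bi}=n^{k/2}\,q^m_{i_1}\otimes\cdots\otimes q^m_{i_k}$$
form an orthonormal basis of $\mathcal L$ as a right $P$-module, and they commute with $P_m$. By (\ref{embed}),
\begin{equation}\label{trans}
q^{m-1}_{\bi}=\sum_{\bj}q^m_{\bj}\,u^m_{\bi\bj}.
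\end{equation}
Thus the $P_m$-bimodules $\mathcal L_m=\sum_{\bi}q^m_{\bi}P_m$ increase and have dense union. If $y\in\mathcal F_k$, then $\sum_{\bi}y(\bi)q^m_{\bi}$ does not depend on $m$, so it is $P$-central. This embeds $\mathcal F_k$ isometrically in the space of central vectors.

Let $\xi$ be a central vector orthogonal to this copy of $\mathcal F_k$. Its projection $\xi_m$ on $\mathcal L_m$ commutes with the factor $P_m$. Hence $\xi_m=\sum_{\bi}x_m(\bi)q^m_{\bi}$ with scalar coefficients, where $x_m\perp\mathcal F_k$ and $\|x_m\|\to\|\xi\|$. By (\ref{trans}),
$$\sum_{\bj}\Big\|x_m(\bj)1-\sum_{\bi}x_{m-1}(\bi)u^m_{\bi\bj}\Big\|_2^2=\|\xi_m-\xi_{m-1}\|^2\to0.$$
Let $j\to\infty$ along a subsequence on which $x_{j\ell+r}$ has a limit $y_r$ for each $0\leq r<\ell$. For $1\leq r<\ell$ and $m=j\ell+r$ we have $u^m=\rho_{p_m}(v^{\sigma_r})$. So (\ref{char}) gives the identity
$$\sum_{\bi}y_{r-1}(\bi)v^{\sigma_r}_{\bi\bj}=y_r(\bj)1\quad\text{in }\C\Gamma.$$
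The trivial character sends $v^{\sigma_r}$ to the identity matrix, whence $y_r=y_{r-1}$. Consequently $y_0$ is fixed by every $v^\sigma$, and $y_0\in\mathcal F_k$. Since also $y_0\perp\mathcal F_k$, we get $\|\xi\|=\|y_0\|=0$.

The central vectors therefore form a space of dimension $C_k$. For $k=1$ this says that $P'\cap Q=\C$. So $Q$ is a hyperfinite II$_1$ factor, and the basis $\sqrt n\,q^0_i$ shows that $[Q:P]=n$. For general $k$, the bimodule $\mathcal L$ is $L^2(Q^{(k)})$, so $\dim(P'\cap Q^{(k)})=C_k$. This is the dimension of its Temperley--Lieb subalgebra.
\end{proof}

\begin{lem}\label{summable}
If $\sum_j|s_j-\tilde s_j|<\infty$, then $P\subset Q$ and $\tilde P\subset\tilde Q$ are isomorphic.
\end{lem}

\begin{proof}
Identify $P_m$ with $\tilde P_m$, and let $\phi_m:Q_m\to\tilde Q_m$ be the trace preserving isomorphism $\sum_iy_iq^m_i\mapsto\sum_iy_i\tilde q^m_i$. For $y=\sum_iy_iq_i^m\in Q_m$,
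$$\phi_{m+1}(y)-\phi_m(y)=\sum_{i,j}y_i(u^{m+1}_{ij}-\tilde u^{m+1}_{ij})\tilde q^{m+1}_j .$$
By (\ref{v}) and (\ref{lip}), this has norm at most $4n\|y\|\,|\theta_{m+1}-\tilde\theta_{m+1}|$. So the maps $\phi_m$ converge pointwise on $\bigcup Q_m$ to a trace preserving $*$-homomorphism. It extends to an embedding $\phi:Q\to\tilde Q$ with $\phi(P)=\tilde P$. Finally, $\phi$ is onto because $[\phi(Q):\tilde P]=n=[\tilde Q:\tilde P]$.
\end{proof}

\noindent We come to the main step: an isomorphism must approximately preserve the algebras $P_m$. We allow a corner in the statement, for use in Section 3.

\begin{lem}\label{rigid}
Let $S$ be $\C$ or $R$, and let $\tilde S$ be a copy of $S$. Suppose that, for a non-zero projection $e\in\tilde P\otimes\tilde S$, an isomorphism identifies $P\otimes S\subset Q\otimes S$ with $e(\tilde P\otimes\tilde S)e\subset e(\tilde Q\otimes\tilde S)e$. Then
$$\lim_{m\to\infty}\ \sup\big\{\|x-E_{\tilde P_m\otimes\tilde S}(x)\|_2:\ x\text{ a unitary of }P_m\otimes S\big\}=0.$$
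\end{lem}

\begin{proof}
Rescale the trace of $\tilde Q\otimes\tilde S$ so that $\tau(e)=1$. Write $E=E_{\tilde P\otimes\tilde S}$. Its restriction to $Q\otimes S$ is the expectation onto $P\otimes S$. Choose increasing matrix algebras $R_\nu\subset S$, with dense union and $\dim R_\nu\leq4^\nu$.

Fix $k<m\leq\nu$. Working inside $Q\otimes S$, define
\begin{equation}\label{ri}
r_i=E_{Q_{m-1}\otimes R_m}(e\tilde q^k_ie)=\sum_jV_{ij}\,q^{m-1}_j,\qquad V_{ij}\in P_{m-1}\otimes R_m .
\end{equation}
The $r_i$ are positive, their sum is $e$, and their expectations onto $P_{m-1}\otimes R_m$ equal $e/n$. This says that $V$ is bistochastic. Put $\varepsilon_{k,m}=\max_i\|\tilde q^k_ie-r_i\|_2$. Since $\tilde q_i^k$ commutes with $\tilde P_k\otimes\tilde S$,
\begin{equation}\label{eps}
\lim_{m\to\infty}\varepsilon_{k,m}=\max_i\|(1-e)\tilde q^k_ie\|_2\leq2\|e-E_{\tilde P_k\otimes\tilde S}(e)\|_2 ,
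\end{equation}
and the right side tends to 0 as $k\to\infty$.

Consider the operators
$$\alpha_{ij}(x)=nE(\tilde q^k_i\,x\,\tilde q^k_j)\ \text{ on }L^2(\tilde P\otimes\tilde S),\qquad
\beta_{ij}(x)=nE(r_i\,x\,r_j)\ \text{ on }P_m\otimes R_\nu.$$
As in (\ref{EK}), on $\tilde P_l\otimes L^2(\tilde S)$ with $l>k$ we have
\begin{equation}\label{alpha}
\alpha_{ij}=K_{ij}^{\tilde u^{k+1}\cdots\tilde u^l}\otimes1,
\end{equation}
and on $P_m\otimes R_\nu=(P_m\otimes R_m)\otimes(R_m'\cap R_\nu)$ we have
\begin{equation}\label{beta}
\beta_{ij}=K_{ij}^{Vu^m}\otimes1 .
\end{equation}
Let $x$ be a unitary of $P_m\otimes R_\nu$. From $x=exe$ we get $\|\alpha_{ij}(x)-\beta_{ij}(x)\|_2\leq2n\varepsilon_{k,m}$. The matrix $\tilde u^{k+1}\cdots\tilde u^l$ is unitary, so (\ref{alpha}) and density give $\frac1n\sum_{i,j}\|\alpha_{ij}(x)\|_2^2=\|x\|_2^2=1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{close}
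\operatorname{Re}\frac1n\sum_{i,j}\langle\alpha_{ij}(x),\beta_{ij}(x)\rangle\geq1-2n^{3/2}\varepsilon_{k,m}.
\end{equation}

Let $\mathcal B$ be an orthonormal basis of $P_m\otimes R_\nu$ consisting of unitaries. On the Hilbert space $L^2(\tilde P\otimes\tilde S)\otimes\overline{P_m\otimes R_\nu}$, consider the operator and the unit vector
$$\Theta=\frac1n\sum_{i,j}\alpha_{ij}\otimes\overline{\beta_{ij}},\qquad\Omega=|\mathcal B|^{-1/2}\sum_{x\in\mathcal B}x\otimes\bar x .$$
Expanding $\beta_{ij}(x)$ in the basis $\mathcal B$ shows that $\operatorname{Re}\langle\Theta\Omega,\Omega\rangle$ is the average over $\mathcal B$ of the left side of (\ref{close}).

To bound this number from above, decompose the first tensor factor as
$$\big(\tilde P_m\otimes L^2(\tilde S)\big)\ \oplus\ \bigoplus_{l>m}(\tilde P_l\ominus\tilde P_{l-1})\otimes L^2(\tilde S).$$
Take $X_{ij}=\overline{K^{Vu^m}_{ij}}$ on $\mathcal H=\overline{P_m\otimes R_m}$. Then $\|X\|\leq1$, and $\dim\mathcal H\leq4^l\dim\tilde P_{l-1}$ for every $l>m$. The identity factors in (\ref{alpha}) and (\ref{beta}) do not affect norms. So $\Theta$ preserves the decomposition, has norm at most 1 on the first summand by Lemma \ref{coeff}, and has norm at most $\lambda$ on all the others by Lemma \ref{gap}.

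Write $d(x)=\|x-E_{\tilde P_m\otimes\tilde S}(x)\|_2$. The component of $\Omega$ outside the first summand has squared norm $|\mathcal B|^{-1}\sum_{x\in\mathcal B}d(x)^2$. Comparing with (\ref{close}), we obtain
$$\int d(x)^2\,dx=\frac1{|\mathcal B|}\sum_{x\in\mathcal B}d(x)^2\leq\frac{2n^{3/2}\varepsilon_{k,m}}{1-\lambda}.$$
The integral is over the unitary group of $P_m\otimes R_\nu$ with its Haar measure, and the equality is Schur orthogonality.

For unitaries $x,y$ of this algebra we have $d(y)\leq d(x)+d(x^*y)$, because $\tilde P_m\otimes\tilde S$ is an algebra and the expectation is contractive. Integrating in $x$ gives
$$d(y)\leq2\Big(\frac{2n^{3/2}\varepsilon_{k,m}}{1-\lambda}\Big)^{1/2}.$$
This bound does not depend on $\nu$, so by Kaplansky's density theorem it holds for all unitaries $y$ of $P_m\otimes S$. It remains to let $m\to\infty$ and then $k\to\infty$, using (\ref{eps}).
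\end{proof}

\noindent We will use the following identity twice. If $G,\tilde G$ are orthogonal projections of the same finite rank, then
\begin{equation}\label{proj}
\|G-\tilde G\|_{\HS}^2=2\|(1-\tilde G)G\|_{\HS}^2 .
\end{equation}

\begin{lem}\label{parameter}
If $P\otimes R\subset Q\otimes R$ and $\tilde P\otimes R\subset\tilde Q\otimes R$ are isomorphic, then $s_j-\tilde s_j\to0$.
\end{lem}

\begin{proof}
Identify the two inclusions, and keep the notation of the preceding proof with $S=R$ and $e=1$. Lemma \ref{rigid} applies in both directions. Let $\delta_m\to0$ bound the two suprema.

Let $z\in A_m$ be a unitary. It commutes with $P_{m-1}\otimes S$, so $\|yzy^*-z\|_2\leq2\delta_{m-1}$ for every unitary $y\in\tilde P_{m-1}\otimes\tilde S$. Hence $z$ is within $2\delta_{m-1}$ of the relative commutant of $\tilde P_{m-1}\otimes\tilde S$ in $\tilde P\otimes\tilde S$, which is $\bigotimes_{l\geq m}\tilde A_l$. It is also within $\delta_m$ of $\tilde P_m\otimes\tilde S$. The product of the expectations onto these last two algebras is $E_{\tilde A_m}$, so
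$$\|z-E_{\tilde A_m}(z)\|_2\leq2\delta_{m-1}+\delta_m .$$
Let $G_m,\tilde G_m$ be the projections of $L^2(P\otimes S)$ onto $A_m,\tilde A_m$. Both have rank $p_m^2$. Summing over an orthonormal basis of unitaries and using (\ref{proj}), we get
\begin{equation}\label{G}
\|G_m-\tilde G_m\|_{\HS}=o(p_m).
\end{equation}

Next we compare the operators
$$T_m=\frac1n\sum_r\Ad\rho_{p_m,\theta_m}(g_r)\ \text{ on }A_m,\qquad
\tilde T_m=\frac1n\sum_r\Ad\rho_{p_m,\tilde\theta_m}(g_r)\ \text{ on }\tilde A_m$$
with the contraction $\tilde T(x)=\sum_iE(\tilde q^0_i\,x\,\tilde q^0_i)$ of $L^2(P\otimes S)$. By (\ref{v}) and (\ref{EK}),
$$T_m(z)=\sum_jE(q_j^{m-1}z\,q_j^{m-1})\quad\text{for }z\in A_m .$$
Take $r_i$ and $V$ from (\ref{ri}), with $k=0$. The entries of $V$ commute with $z$ and with the $q^{m-1}_j$, so
\begin{equation}\label{pinch}
\sum_ir_i\,z\,r_i=\sum_{j,j'}\Big(\sum_iV_{ij}V_{ij'}\Big)q^{m-1}_jz\,q^{m-1}_{j'} .
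\end{equation}
As $m\to\infty$, $r_i$ tends to the projection $\tilde q^0_i$, and therefore
$$\sum_j\tau(V_{ij}-V_{ij}^2)=n\,\tau(r_i-r_i^2)\to0 .$$
Thus $\|V_{ij}-V_{ij}^2\|_2\to0$. For $j\neq j'$ we have $V_{ij'}\leq1-V_{ij}$, which gives
$$\|V_{ij}V_{ij'}\|_2^2\leq\tau(V_{ij}V_{ij'})\leq\tau(V_{ij}-V_{ij}^2)\to0 .$$
So the coefficient $\sum_iV_{ij}V_{ij'}$ in (\ref{pinch}) tends in $\|\cdot\|_2$ to 1 if $j=j'$, and to 0 otherwise. We conclude that $\|\tilde T(z)-T_m(z)\|_2\to0$, uniformly over the unitaries $z\in A_m$.

The computation (\ref{pinch}) can also be made in the second tower, with the magic unitary $\tilde u^1\cdots\tilde u^{m-1}$ in place of $V$. It shows that $\tilde T$ equals $\tilde T_m$ on $\tilde A_m$. Together with (\ref{G}), this yields
$$\|T_m\|_{\HS}=\|\tilde TG_m\|_{\HS}+o(p_m)=\|\tilde T\tilde G_m\|_{\HS}+o(p_m)=\|\tilde T_m\|_{\HS}+o(p_m).$$
On the other hand,
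$$\frac{\|T_m\|_{\HS}^2}{p_m^2}=\frac1{n^2}\sum_{r,r'}\big|\tau(\rho_{p_m,\theta_m}(g_r^{-1}g_{r'}))\big|^2 .$$
Only four terms of this sum depend on $\theta_m$, namely those of $ab$, $ba$, $ab^2$ and $b^2a$. Each equals $|\tau(\rho_{p_m,\theta_m}(ab))|^2$. By (\ref{f}) we obtain $|f(\theta_m)|^2-|f(\tilde\theta_m)|^2\to0$. Since $|f|$ is continuous and strictly increasing on $[0,\theta_*]$, it follows that $\theta_m-\tilde\theta_m\to0$.
\end{proof}

\noindent Lemmas \ref{graph}, \ref{summable} and \ref{parameter} together prove Theorem \ref{main}.

\section{More non-isomorphic subfactors}

Each subfactor of Theorem \ref{main} gives rise to a further one-parameter family. For $t>0$, let $P^t\subset Q^t$ be the amplification of $P\subset Q$. For $t\leq1$ it is $ePe\subset eQe$, where $e\in P$ is a projection of trace $t$. Amplification preserves hyperfiniteness, the index and the standard invariant. The numbers $t$ for which $P^t\subset Q^t$ is isomorphic to $P\subset Q$ form the \emph{relative fundamental group}, studied for group-type subfactors in \cite{BNP} and \cite{BV}.

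\begin{prop}
If $P_s\subset Q_s$ is isomorphic to $P_{\tilde s}^t\subset Q_{\tilde s}^t$, then $t=1$. In particular the relative fundamental group of $P_s\subset Q_s$ is trivial, and its amplifications are pairwise non-isomorphic.
\end{prop}

\begin{proof}
Exchanging $s$ and $\tilde s$ if necessary, we may assume $t\leq1$. Apply Lemma \ref{rigid} with $S=\C$ and a projection $e\in\tilde P$ of normalized trace $t$. Let $G,\tilde G$ be the projections of $L^2(\tilde P)$ onto $P_m$ and $\tilde P_m$. Both have rank $D=\dim P_m$, so the lemma and (\ref{proj}) give $\|G-\tilde G\|^2_{\HS}=o(D)$.

Let $L$ be left multiplication by $1-e$. Then $LG=0$, while an orthogonal basis of unitaries of $\tilde P_m$ shows that $\|L\tilde G\|_{\HS}^2=(1-t)D$. Hence $t=1$.
\end{proof}

\noindent Finally we consider central sequences, whose role in splitting off a copy of $R$ from a subfactor was analysed by Bisch (\cite{Bi}).

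\begin{prop}\label{central}
Let $(x_k)$ be a bounded sequence in $P_s$ such that $\|x_ky-yx_k\|_2\to0$ for all $y\in Q_s$. Then $\|x_k-\tau(x_k)1\|_2\to0$.
\end{prop}

\begin{proof}
Let $T(x)=\sum_iE_P(q^0_i\,x\,q^0_i)$. By (\ref{EK}), $T=\frac1n\sum_iK_{ii}^{u^1\cdots u^m}$ on $P_m$. Lemma \ref{gap}, with $\mathcal H=\C$ and $X=1_n$, shows that $T$ has norm at most $\lambda$ on $L^2(P)\ominus\C=\bigoplus_m(P_m\ominus P_{m-1})$. Therefore
$$(1-\lambda)\|x_k-\tau(x_k)1\|_2\leq\|x_k-T(x_k)\|_2 .$$
The right side tends to 0, because $x_k$ asymptotically commutes with the projections $q_i^0$.
\end{proof}

\begin{obs}
The conclusion of Proposition \ref{central} fails for $P_{\tilde s}\otimes R\subset Q_{\tilde s}\otimes R$. These tensor products thus form a second unclassifiable family, with no isomorphism class in common with the first.

The conclusion also fails for every spin model subfactor. There the Jones projections of the iterated basic construction lie in the smaller factor and form a non-trivial central sequence of the larger one. So no $P_s\subset Q_s$ is a spin model subfactor. In particular, a spin model subfactor of index $n\geq5$ with principal graph $A_\infty$, such as those of \cite{BiN}, is never determined among hyperfinite subfactors by its standard invariant.
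\end{obs}

\end{document}
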